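\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Almost all Bers slices are in general position}
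\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Throughout, $S$ is a closed oriented surface of genus $g\geq2$, and $n=3g-3$. The $\SL_2\C$-characters of $\pi_1(S)$ form an irreducible affine variety $\X$ of dimension $2n$. A point $Y$ of the Teichm\"uller space $\T$ determines a \emph{Bers slice} $\B_Y\subset\X$, the $n$-dimensional complex manifold of quasi-Fuchsian characters whose conformal boundary on a given side is $Y$ \cite{bers}. It is the image of an open set under the holonomy map
$$\hol:Q(Y)\to\X,$$
where $Q(Y)\simeq\C^n$ is the space of holomorphic quadratic differentials, identified with the space of projective structures on $Y$.

Dumas and Kent proved that $\B_Y$ is Zariski dense \cite{dk}. Equivalently, it meets every algebraic hypersurface in the expected dimension. In higher codimension, Dumas showed that $\B_Y$ has discrete intersection with the variety of characters that extend over a $3$-manifold bounded by $S$ \cite{skinning}.

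Our main result treats all subvarieties at once. Say that a subset of $\T$ has \emph{dimension at most $e$} if it is covered by countably many locally closed complex submanifolds of dimension at most $e$. A property holds for \emph{very general} $Y$ if it holds outside a set of dimension at most $n-1$.

\begin{bigthm}\label{thm:A}
For very general $Y\in\T$ the following holds. If $V\subset\X$ is any irreducible algebraic subvariety, then every irreducible component of $\B_Y\cap V$ has dimension exactly $\max(0,\dim V-n)$.
\end{bigthm}

The excluded set does not depend on $V$, and it is never empty. Indeed, suppose that $Y$ covers a hyperbolic orbifold $O$ whose Teichm\"uller space has dimension $e$, with $0<e<n$. One may take $Y$ hyperelliptic if $g\geq3$, and bielliptic if $g=2$. The projective structures lifted from $O$ form an $e$-dimensional family through the Fuchsian one. Their holonomies extend to $\pi_1(O)$, so they lie in a variety of dimension $2e$, and $e>\max(0,2e-n)$.

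Theorem \ref{thm:A} follows from a bound which these examples attain. Let $A\subset Q(Y)$ be a connected complex submanifold, not necessarily closed. Restrict to $A$ both the traces of the holonomy and the linear functions on $Q(Y)$. Let $\tau(A)$ be the transcendence degree of the former over the field that the latter generate over $\C$.

\begin{bigthm}\label{thm:B}
For each integer $e\geq0$, the set of $Y\in\T$ for which some $A\subset Q(Y)$ of positive dimension satisfies $\tau(A)\leq\dim A+e$ has dimension at most $e$.
\end{bigthm}

In particular, if $Y$ is very general and $A$ is Zariski dense in $Q(Y)$, then the graph of $\hol|_A$ has Zariski closure of dimension at least $\dim A+2n$. This is the analogue of Ax's inequality for the exponential function \cite{ax}. For the Riemann--Hilbert correspondence in rank one, such an inequality is due to Pila and Tsimerman \cite{pt}.

For \emph{every} $Y$ we obtain the same inequality, and its extension to derivatives, away from a thin subset of $Q(Y)$. Let $\X^*\subset\X$ be the symplectic manifold of irreducible characters, and let $J^k$ be the variety of $k$-jets of local Lagrangian immersions from $Q(Y)$ to $\X^*$. Thus $J^0=Q(Y)\times\X^*$. The map $\hol$ is such an immersion, so it has a prolongation $j^k\hol:Q(Y)\to J^k$.

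\begin{bigthm}\label{thm:C}
For every $Y\in\T$ there is a countable union $\E_Y$ of proper closed analytic subsets of $Q(Y)$ with the following property. If $k\geq0$ and $Z\subset J^k$ is an irreducible algebraic subvariety, then each positive-dimensional irreducible component of $(j^k\hol)^{-1}(Z)$ either lies in $\E_Y$ or has codimension equal to that of $Z$.
\end{bigthm}

The theorem of Dumas and Kent is the case where $k=0$ and $Z$ is the product of $Q(Y)$ with a hypersurface. One may hope that orbifold covers account for all exceptions in Theorems \ref{thm:A} and \ref{thm:C}. That is not proved here.

Here is an outline. If Theorem \ref{thm:B} failed, the offending sets $A$ would fit together, as $Y$ varies, into an analytic family whose dimension exceeds the number $d$ of independent traces on it. Rescaling the family gives a limit set in the bundle of quadratic differentials. We show that at each point of this set, the real parts of the periods span a rational vector space of dimension at most $d$. Since periods are local coordinates on strata, an open piece of the limit set lies in a copy of $\C^{d}\times\R^{2n-d}$. This contradicts the maximum principle. Theorem \ref{thm:C} is proved in \S\S\ref{sec:merging}--\ref{sec:jets}. It uses the full asymptotic expansion of the holonomy, in which Stirling's series appears whenever two zeros merge.

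\section{Projective structures and periods}

Using simultaneous uniformization, write $Y=\Omega_Y/\Gamma_Y$, where the quasi-Fuchsian group $\Gamma_Y\subset\SL_2\C$ and the disk $\Omega_Y\subset\C$ vary holomorphically with $Y$. Regard $\phi\in Q(Y)$ as a function on $\Omega_Y$. The group $\pi_1(S)$ acts on the solutions of
\begin{equation}\label{eq:ode}
u''=\phi u,
\end{equation}
viewed as $(-\frac12)$-differentials, and preserves the Wronskian $W(u,\tilde u)=u\tilde u'-u'\tilde u$. The character of this action is $\hol(Y,\phi)$. This parametrization differs from the one in \cite{dk} by an affine change of $Q(Y)$, which affects none of our statements.

We use the following standard facts; see \cite{survey}. The map $\hol$ is holomorphic on the bundle of quadratic differentials, which we trivialize as $\T\times\C^n$. It takes values in $\X^*$ and embeds each fiber. The fibers are Lagrangian for Goldman's algebraic symplectic form \cite{goldman}, because their tangent vectors are represented by holomorphic $1$-forms, and the wedge product of two such forms vanishes.

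The nonzero differentials in $\T\times\C^n$ are partitioned into \emph{strata}, according to the orders of their zeros and to whether they are squares. The \emph{period} of a saddle connection of $q$ is the integral of $\sqrt q\,dz$ along it. Each stratum is a locally closed complex submanifold, and near any of its points the periods of suitable saddle connections are holomorphic coordinates on it \cite{veech} \cite{masur-smillie}.

\section{Positive paths}

For $q\neq0$, let $\Sigma_q\to Y$ be the double cover, possibly disconnected, on which $\sqrt q\,dz$ is a holomorphic $1$-form. Let $\Sigma_q^\circ$ be the part lying over the complement of the zeros of $q$. A piecewise smooth path in $\Sigma_q^\circ$ is \emph{positive} if $\re(\sqrt q\,dz)$ is positive on all of its tangent vectors. We use the same word for paths in $\Omega_Y$ equipped with a branch of $\sqrt q$. The next lemma goes back to Calabi \cite{calabi}.

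\begin{lem}\label{lem:loops}
Every point of $\Sigma_q^\circ$ lies on a positive loop, and positive loops span $H_1(\Sigma_q;\Q)$.
\end{lem}

\begin{proof}
The horizontal flow preserves a finite area, so almost every orbit is recurrent. Hence some orbit segment starts just to the right of a given point $x$ and ends just to its left. Two short segments close it up to a positive loop through $x$.

Perturbing this loop near $x$ shows that the classes of the relation ``joined by positive paths in both directions'' are open. They are therefore the components of $\Sigma_q^\circ$. Now represent a homology class by polygons without vertical sides. If a side is the reverse of a positive path $\alpha$, replace it by a positive path $\beta$ with the same initial and terminal points. This changes the class by that of the positive loop $\alpha\beta$.
\end{proof}

The WKB method describes \eqref{eq:ode} when $\phi=t^2q$ and $t\to+\infty$. There is a unique formal series $P=\sum_{i\geq0}t^{1-2i}P_i$ with $P_0=\sqrt q$ and
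\begin{equation}\label{eq:P}
P^2-\tfrac12\{{\textstyle\int}P\,dz;z\}=t^2q,
\end{equation}
where braces denote the Schwarzian derivative. Each $P_i\,dz$ is a meromorphic $1$-form on $\Sigma_q$. It is holomorphic on $\Sigma_q^\circ$ and odd under the covering involution. Let $P^{[m]}$ be the sum of the terms with $i\leq m$.

A \emph{degenerating sequence} with \emph{limit} $(Y,q)$ is a sequence $(Y_j,t_j^2q_j)$ with $t_j\to+\infty$ and $(Y_j,q_j)\to(Y,q)$, where $q\neq0$. Let $u=(u_j)$ be a sequence of nonzero solutions of the corresponding equations. We call $u$ an \emph{eigensolution} if there is an element of $\pi_1(S)$ whose holonomy, for all large $j$, is noncentral and has $u_j$ as an eigenvector. We call $u$ \emph{recessive} at a point $x\in\Omega_Y$ with $q(x)\neq0$, for a given branch of $\sqrt q$, if
$$u_j'/(t_ju_j)\to-\sqrt q\quad\text{uniformly near }x.$$

\begin{lem}\label{lem:wkb}\leavevmode
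\begin{enumerate}
\item Let $c$ be a positive loop for $q_0\in Q(Y)$. For $q\in Q(Y)$ near $q_0$ and $t$ large, the holonomy of $t^2q$ along $c$ has a unique eigenvalue $\lambda_c$ of modulus greater than $1$. For every $m$, uniformly in $q$,
$$\lambda_c(t^2q)=\pm\exp\Big(\oint_cP^{[m]}dz+O(t^{-2m-1})\Big).$$
\item Given a degenerating sequence, a point $x$ with $q(x)\neq0$, and a branch of $\sqrt q$, some eigensolution is recessive at $x$.
\item A sequence of solutions that is recessive at the end of a positive path is recessive along the whole path.
\end{enumerate}
\end{lem}

\begin{proof}
Put $ds=P^{[m]}dz$ and $y=(P^{[m]})^{1/2}u$. Up to the sign of $y$, these are independent of the projective coordinate $z$. By \eqref{eq:P} the equation becomes $y_{ss}=(1+2\epsilon)y$, where $\epsilon=O(t^{-2m-2})$ on compact subsets of $\Sigma_q^\circ$. The functions $a=y-y_s$ and $r=(y+y_s)/(y-y_s)$ satisfy
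\begin{equation}\label{eq:riccati}
r_s=2r+\epsilon(1+r)^2,\qquad(\log a)_s=-1-\epsilon(1+r).
\end{equation}
On a positive path we have $\re ds\geq\kappa|ds|$ for some $\kappa>0$ and all large $t$. Hence, for a suitable $C$, backward transport along the path carries each disk $|r|\leq\delta$ with $Ct^{-2m-2}\leq\delta\leq1$ into itself. These estimates are uniform under small changes of the path and of $(Y,q)$. Taking $m=0$, we see that $u$ is recessive exactly where $r\to0$ locally uniformly. This gives (3).

Backward transport around a positive loop has a fixed point in the smallest of these disks. The fixed point is an eigenline of the holonomy, and the second equation of \eqref{eq:riccati} computes its eigenvalue. Taking the reciprocal gives (1).

For (2), use a positive loop through $x$, perturbed so as to close up on $Y_j$. The resulting eigensolution has $r\to0$ along the loop. Every point near $x$ is joined to a fixed later point of the loop by a positive path, so $r\to0$ uniformly near $x$.
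\end{proof}

\section{Valuations}

Fix a degenerating sequence with limit $(Y,q)$, and a nonprincipal ultrafilter $\omega$ on the indices. Sequences of complex numbers, modulo equality $\omega$-almost everywhere, form an algebraically closed field $\K$. The traces of the holonomy are elements of $\K$. For $a\in\K$ put
$$v(a)=\lim\nolimits_\omega\,t_j^{-1}\log|a_j|\in[-\infty,\infty].$$
In this section we drop the index $j$, and limits are taken along $\omega$.

For a sequence $u$ of solutions, let $v_z(u)=v(|u(z)|+|u'(z)|/t)$. By Gr\"onwall's inequality, the functions $t^{-1}\log(|u|+|u'|/t)$ are uniformly Lipschitz on compact sets. So if $v_z(u)$ is finite at one point, it is finite and continuous on $\Omega_Y$. Clearly $v(W(u,\tilde u))\leq v_z(u)+v_z(\tilde u)$. Where $u$ is recessive,
\begin{equation}\label{eq:decay}
v_z(u)=v(u(z))=\mathrm{const}-\re\int^z\sqrt q\,dz.
\end{equation}

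The following lemma lets us detect each zero of $q$, whatever its order, from the holonomy.

\begin{lem}\label{lem:triple}
For each zero $p\in\Omega_Y$ of $q$, there are eigensolutions $a,b,c$ with $v_p(a)=v_p(b)=v_p(c)=0$ and
$$v(W(a,b))=v(W(b,c))=v(W(a,c))=0.$$
\end{lem}

\begin{proof}
If $p$ has order $m$, a neighborhood of $p$ is a Euclidean cone. Take polar coordinates $(\rho,\theta)$ on it, with $\theta\in\R/(m+2)\pi\Z$, so that the rays $\theta=i\pi$ are horizontal. Here $i\in\Z/(m+2)$. Fix a small $\rho_0$. On the sector
$$S_i=\{0<\rho<\rho_0,\ |\theta-i\pi|<3\pi/2\},$$
let $\zeta_i$ be the branch of $\int_p\sqrt q\,dz$ that is positive on the central ray. Let $u_i$ be an eigensolution that is recessive at the point $\zeta_i=\rho_0$ for the branch $\zeta_i'$. Scale it so that $|u_i(p)|+|u_i'(p)|/t=1$.

Each point of $S_i$ is joined to the point $\zeta_i=\rho_0$ by a positive path. If $|\theta-i\pi|<\pi$, a straight segment will do. Otherwise, first cross the negative real axis of $\zeta_i$ while increasing $\re\zeta_i$ slightly. Thus $u_i$ is recessive on $S_i$, and $v(u_i(z))=-\re\zeta_i(z)$ there.

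Write $W_{i,l}=W(u_i,u_l)$. On $i\pi\leq\theta\leq(i+1)\pi$ we have $\zeta_{i+1}=-\zeta_i$, so
$$W_{i,i+1}=2t\,u_iu_{i+1}(\zeta_i'+o(1)).$$
Hence $v(W_{i,i+1})=0$. Moreover, the holomorphic functions $f_i=2t\,u_iu_{i+1}/W_{i,i+1}$ satisfy $f_i^2q\to1$ uniformly on the arc $i\pi\leq\theta\leq(i+1)\pi$ of any small circle about $p$.

We have $v(W_{i-1,i+1})\leq0$, and it is enough to show that equality holds for some $i$. Suppose not. The linear relation among three solutions gives
$$f_{i-1}+f_i=\frac{2t\,u_i^2\,W_{i-1,i+1}}{W_{i-1,i}\,W_{i,i+1}}.$$
Since $|u_i(z)|\leq e^{Ct|z-p|}$, the right side tends to $0$ uniformly on a small disk about $p$, for every $i$. Therefore $f_0^2q\to1$ uniformly on a whole circle about $p$. But $f_0^2q$ vanishes at $p$, which contradicts the maximum principle.
\end{proof}

\begin{thm}\label{thm:rank}
Let $K_0\subset\K$ be a subfield on whose nonzero elements $v$ vanishes. Suppose that the traces have transcendence degree at most $d$ over $K_0$. Then the real parts of the periods of all saddle connections of $q$ span a $\Q$-vector space of dimension at most $d$.
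\end{thm}

\begin{proof}
Let $K\subset\K$ be the algebraic closure of the field generated by $K_0$ and the traces. Let $\Lambda$ be the $\Q$-span of the finite values of $v$ on $K$. Elements with $\Q$-independent values are algebraically independent over $K_0$, since distinct monomials in them have distinct values. So $\dim\Lambda\leq d$.

The holonomies define an irreducible representation of $\pi_1(S)$ on a plane over $\K$. Its traces lie in the algebraically closed field $K$, so it is defined over $K$ in some basis. The line spanned by any eigensolution is then defined over $K$.

Let $p,a,b,c$ be as in Lemma \ref{lem:triple}, and let $u$ be an eigensolution with $v_p(u)$ finite. Expanding $u$ in the basis $a,b$ shows that $v_p(u)$ is the larger of $v(W(u,a))$ and $v(W(u,b))$. Exchanging $a$ and $b$ if necessary, we get
$$2v_p(u)=v(I_p),\qquad I_p=\frac{W(u,a)^2\,W(b,c)}{W(a,b)\,W(a,c)}.$$
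For two zeros $p$ and $p'$, the ratio $I_p/I_{p'}$ is unchanged by rescaling $W$ or any of the seven eigensolutions involved. It therefore lies in $K$, and so $v_p(u)-v_{p'}(u)\in\Lambda$.

Now consider a nonvertical saddle connection from $p$ to $p'$ in $\Omega_Y$, with the branch of $\sqrt q$ that makes it positive. Use the notation of the previous proof at $p'$. The saddle connection arrives along a ray with $\pi/2<|\theta-i\pi|<3\pi/2$ for some $i$, and on this ray our branch is $\zeta_i'$. By Lemma \ref{lem:wkb}(3), $u_i$ is recessive along the interior of the saddle connection. By \eqref{eq:decay} and continuity,
\[
\re\int_p^{p'}\sqrt q\,dz=v_p(u_i)-v_{p'}(u_i)\in\Lambda.\qedhere
\]
\end{proof}

\begin{remark}
The use of valuations follows Morgan and Shalen \cite{morgan-shalen}, and the bound on $\dim\Lambda$ plays the part of Bergman's theorem in \cite{dk}. For fixed $Y$, Dumas \cite{limits} showed that the dual tree of $q$ maps onto a limit tree of the holonomy, possibly with folding at multiple zeros. Lemma \ref{lem:triple} is needed because such folding could otherwise conceal a relative period.
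\end{remark}

\section{Limit sets of analytic families}

\begin{thm}\label{thm:family}
Let $U\subset\T$ be a connected, locally closed complex submanifold. Let $\A\subset U\times\C^n$ be an irreducible closed analytic set with $\dim\A>\dim U$. Then the traces on $\A$ have transcendence degree at least $\dim\A$ over the ring of restrictions to $\A$ of $\mathcal O(U)[\phi_1,\dots,\phi_n]$.
\end{thm}

\begin{proof}
Let $d$ be this transcendence degree. Choose a countable subring $R$ of the ring of restrictions over which the traces already have transcendence degree $d$. Enumerate the nonzero elements $f_1,f_2,\dots$ of $R$, and for $(Y,t^2q)\in\A$ put
$$\mu_i(Y,q,t)=t^{-1}\log|f_i(Y,t^2q)|.$$
As $f_i$ is polynomial on the fibers, we have
\begin{equation}\label{eq:upper}
\mu_i\leq o(1)\quad\text{as }t\to\infty,
\end{equation}
uniformly for $(Y,q)$ in compact subsets of $U\times\C^n$.

Call a degenerating sequence in $\A$ \emph{tame} if its limit lies over $U$ and every $\mu_i$ tends to $0$ along it. Let $\cC$ be the set of limits of tame sequences. By a diagonal argument, $\cC$ is closed in $U\times(\C^n\setminus0)$.

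\emph{The set $\cC$ is nonempty.} Choose $x\in\A$ at which no $f_i$ vanishes. The fiber of $\A\to U$ has positive dimension at $x$. By the maximum principle, for each $N$ and all large $t$ this fiber contains a point with $\|\phi\|=t^2$ at which $|f_1\cdots f_N|\geq|(f_1\cdots f_N)(x)|$. By \eqref{eq:upper}, the functions $\mu_1,\dots,\mu_N$ tend to $0$ at these points as $t\to\infty$. A diagonal subsequence is tame.

\emph{Local form of $\cC$.} Evaluation along a tame sequence embeds $R$ in $\K$, and $v$ vanishes on the nonzero elements of its fraction field $K_0$. The traces have transcendence degree at most $d$ over $K_0$. By Theorem \ref{thm:rank}, each point of $\cC$ lies in a period chart of its stratum, in the subset where the real part of the period vector belongs to some rational subspace of dimension at most $d$.

Countably many compact pieces of such subsets cover $\cC$. By Baire's theorem, one of them contains a neighborhood in $\cC$ of some point $p$. Make a linear change of the period coordinates, and adjoin defining functions of the stratum. This gives holomorphic coordinates
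$$(\xi,\eta)\in\C^{d'}\times\C^{2n-d'},\qquad d'\leq d,$$
on $\T\times\C^n$, centered at $p$, such that \emph{$\eta$ is real on $\cC$}. We take the chart small enough that it avoids $q=0$ and that $U\times\C^n$ is closed in it.

\emph{The maximum principle.} Suppose that $\dim\A>d$. Take a tame sequence with $p_j=(Y_j,q_j)\to p$. The analytic set
$$\A_j=\{(Y,q):(Y,t_j^2q)\in\A,\ \xi(Y,q)=\xi(p_j)\}$$
has positive dimension at $p_j$. For fixed $N$, consider on $\A_j$ the function
$$\psi=-\re\sum_l\eta_l^2+N\sum_{i\leq N}\mu_i(\,\cdot\,,t_j).$$
It is a positive multiple of the logarithm of the modulus of a holomorphic function, and $\psi(p_j)\to0$. Fix a small $\varepsilon>0$. By the maximum principle there are points of $\A_j$ with $\|\eta\|=\varepsilon$ and $\psi\geq-o(1)$ as $j\to\infty$. By \eqref{eq:upper}, these points satisfy
$$\re\sum_l\eta_l^2\leq o(1),\qquad-\varepsilon^2/N-o(1)\leq\mu_i\leq o(1)\quad(i\leq N).$$
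Let $N\to\infty$, take $j=j(N)$ large enough, and pass to a subsequence. We obtain a tame sequence whose limit has $\xi=0$, $\|\eta\|=\varepsilon$ and $\re\sum\eta_l^2\leq0$. This is impossible, since $\eta$ is real on $\cC$.
\end{proof}

\begin{remark}
The idea of excluding an analytic set by confining its limit points to a totally real set comes from \cite{skinning}. There $Y$ is fixed, and the confinement comes from isotropy. Letting $Y$ vary allows us to use period coordinates instead, so that only the dimension matters.
\end{remark}

\section{Intersections}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Embed $\X$ in an affine space by finitely many traces that generate all traces over $\Q$. Suppose that $A\subset Q(Y)$ has dimension $k\geq1$ and that $\tau(A)=d\leq k+e$. Let $G_1,\dots,G_r$ be polynomials defining the Zariski closure of the graph of $\hol|_A$. There is a polynomial $G_0(\phi)$, not identically zero on $A$, such that
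\begin{itemize}
\item[($*$)] the fibers of $\{G_1=\dots=G_r=0\}$ over $\{G_0\neq0\}\subset\C^n$ have dimension at most $d$.
\end{itemize}
There are countably many choices of $k$, $d$, $r$ and a bound on the degrees, so we may fix them. Let $h\in\C^M$ be the vector of coefficients of $G_0,\dots,G_r$. Condition ($*$) is constructible in $h$.

Let $\cZ\subset\T\times\C^n\times\C^M$ consist of the triples $(Y,\phi,h)$ such that $\phi$ lies on a component of dimension at least $k$ of
$$\{\phi'\in\C^n:G_i(\phi',\hol(Y,\phi'))=0\text{ for }1\leq i\leq r\}.$$
By the Cartan--Remmert theorem on fiber dimension, $\cZ$ is a closed analytic set. Let $\cZ'\subset\cZ$ be the subset where ($*$) holds and $G_0(\phi)\neq0$. The surfaces in question lie in the image of $\cZ'\to\T$.

The set $\cZ'$ is a countable union of complex manifolds on each of which this projection has constant rank. Its image is therefore a countable union of connected, locally closed submanifolds $U$, each admitting a holomorphic section $Y\mapsto(Y,\phi(Y),h(Y))$ of $\cZ'$. We must show that $\dim U\leq e$.

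The set $\{(Y,\phi)\in U\times\C^n:(Y,\phi,h(Y))\in\cZ\}$ is closed and analytic, and its fibers over $U$ have dimension at least $k$ at every point. Let $\A$ be an irreducible component containing the graph of $Y\mapsto\phi(Y)$. Then $\A$ maps onto $U$, and at a general point of $\A$ we see that $\dim\A\geq\dim U+k$. Also, $G_0$ is not identically zero on $\A$.

Consider the countable ring of functions on $\A$ generated over $\Q$ by the coordinates of $h$ and $\phi$ and by the traces. Evaluation at a suitable point of $\A$ is injective on this ring. Applying ($*$) at that point shows that the traces have transcendence degree at most $d$ over $\Q(h,\phi)$. Theorem \ref{thm:family} now gives
\[
\dim U+k\leq\dim\A\leq d\leq k+e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Exclude the set given by Theorem \ref{thm:B} for $e=n-1$. If $A$ is the smooth locus of a positive-dimensional component of $\hol^{-1}(V)$, then $\dim V\geq\tau(A)\geq\dim A+n$. On the other hand, $\hol(Q(Y))$ is locally defined in $\X^*$ by $n$ equations. So every component of its intersection with $V$ has dimension at least $\dim V-n$. This proves the theorem for $\hol(Q(Y))$, and hence for its open subset $\B_Y$.
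\end{proof}

\section{Merging zeros}\label{sec:merging}

From now on $Y$ is fixed and arbitrary. Let $Q^\circ\subset Q(Y)$ be the set of differentials with simple zeros, and let $\widetilde Q$ be its universal cover. Over $\widetilde Q$ we identify the odd parts of the groups $H_1(\Sigma_q;\C)$ with a single space $H$. It has dimension $2n$ and a nondegenerate intersection form $\langle\,,\rangle$. An odd form has no residue at a branch point, so we may define the \emph{formal periods}
$$\Pi_\gamma=\oint_\gamma P\,dz\ \in\ \mathcal O(\widetilde Q)((t^{-1})),\qquad\gamma\in H.$$
Let $q_1,\dots,q_n$ be linear coordinates on $Q(Y)$. In keeping with $\phi=t^2q$, put $x_a=t^2q_a$ and $D_a=t^{-2}\partial/\partial q_a$. Let $\D$ be the integral domain generated over $\C$ by the $x_a$ and all derivatives $D^\alpha\Pi_\gamma$.

The local model for two merging zeros is the Weber potential $\Theta=w^2/4-E$. Let $P^W(w,E,t)$ be its series \eqref{eq:P}, for the branch $\sqrt\Theta\sim w/2$. We use the known formula for its Voros coefficient \cite{takei}:
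\begin{equation}\label{eq:voros}
\begin{gathered}
2\int_{2\sqrt E}^\infty(P^W-t\sqrt\Theta)\,dw=F(tE),\\
F(\sigma)=\sum_{i\geq1}\frac{(2^{1-2i}-1)B_{2i}}{2i(2i-1)}\,\sigma^{1-2i}.
\end{gathered}
\end{equation}
Here the $B_{2i}$ are the Bernoulli numbers. The left side is the integral along a path that comes from infinity on the other sheet, turns around the branch point, and returns. The series $F$ is Stirling's series for $\log\Gamma(\sigma+\frac12)-\sigma\log\sigma+\sigma-\frac12\log2\pi$.

The next lemma is H\"older's theorem in formal guise, with the usual proof; compare \cite{hs}.

\begin{lem}\label{lem:holder}
The series $F,F',F'',\dots$ are algebraically independent over $\C(\sigma)$.
\end{lem}

\begin{proof}
It suffices to treat $\Psi=\sigma^{-1}+F''$, which satisfies $\Psi(\sigma+1)-\Psi(\sigma)=-(\sigma+\frac12)^{-2}$. Suppose that $\Psi,\dots,\Psi^{(m)}$ are dependent, with $m$ minimal. Their K\"ahler differentials over $\C(\sigma)$ then satisfy a unique relation $d\Psi^{(m)}=\sum_{i<m}c_i\,d\Psi^{(i)}$. The shift $\sigma\mapsto\sigma+1$ fixes each $d\Psi^{(i)}$. So it fixes the Laurent series $c_i$, which are therefore constants.

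Thus $\Psi^{(m)}-\sum c_i\Psi^{(i)}$ is algebraic over $\C(\sigma)$. Its normalized trace is a rational function $r$ such that $r(\sigma+1)-r(\sigma)$ has exactly one pole, at $-\frac12$. No such function exists.
\end{proof}

Suppose that $q_*\in Q(Y)$ has one double zero and that its other zeros are simple. For $q\in Q^\circ$ near $q_*$, a small disk about the double zero lifts to an annulus in $\Sigma_q$. The core of this annulus, transported along any path in $Q^\circ$, is a \emph{vanishing cycle} in $H$.

\begin{lem}\label{lem:derivation}
Let $\gamma$ be a vanishing cycle and $h$ a polynomial in one variable. There is a derivation of $\D$ over $\C[x]$ that commutes with the $D_a$ and sends each $\Pi_\delta$ to $\langle\delta,\gamma\rangle\,h(\Pi_\gamma)$.
\end{lem}

\begin{proof}
\emph{Normal form.} We first reduce to the Weber potential, as in \cite{akt}. Choose a coordinate $y$ near the double zero in which $q_*=\frac14y^2dy^2$. Let $\ell_\rho$ be the Banach algebra of power series that converge absolutely on $|y|\leq\rho$. The linearization of $(w,E)\mapsto(w^2/4-E)w_y^2$ at $(y,E)$ is
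\begin{equation}\label{eq:linear}
(\dot w,\dot E)\mapsto\tfrac12y(y\dot w)_y-2E\dot w_y-\dot E.
\end{equation}
It sends $(y^m,0)$ to $\frac12(m+1)y^{m+1}-2mEy^{m-1}$. By a Neumann series, it is an isomorphism from $\{\dot w:\dot w_y\in\ell_\rho\}\oplus\C$ to $\ell_\rho$ whenever $4|E|<\rho^2$.

The implicit function theorem gives a coordinate $w_0$ and a number $E_0$ with $q=(w_0^2/4-E_0)dw_0^2$. They depend holomorphically on $q$ in a ball $N$ about $q_*$. At $q_*$ we have $dE_0(\dot q)=-\dot q|_{y=0}$. Since $Q(Y)$ has no base points, we may assume that $E_0$ belongs to a coordinate system $(E_0,b_2,\dots,b_n)$ on $N$ centered at $q_*$.

Next we solve
$$t^2q=t^2(w^2/4-E)\,w_z^2-\tfrac12\{w;z\}$$
for formal series $w=\sum w_it^{-2i}$ and $E=\sum E_it^{-2i}$. At each order we must invert \eqref{eq:linear}, with $w_0,E_0$ in place of $y,E$. This is possible for every radius $\rho>2|E_0|^{1/2}$. So, after shrinking $N$ once, all coefficients are holomorphic for $z$ in one disk and $q\in N$. The chain rule for the Schwarzian and uniqueness in \eqref{eq:P} give $P\,dz=P^W(w,E,t)\,dw$.

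\emph{The periods.} Put $\sigma=tE$, and call the elements of $\mathcal O(N)((t^{-1}))$ \emph{regular}. The residue of $P^W$ at infinity gives $\Pi_\gamma=\pm2\pi i\sigma$.

Fix a point $z_1$ on the boundary of a small disk about the double zero. Let $\beta$ be an arc that joins the two lifts of $z_1$ by turning around one of the two nearby zeros. It crosses the annulus once. Hence any $\delta\in H$ is the sum of $\pm\langle\delta,\gamma\rangle\beta$ and a chain outside the annulus, and the integral over the latter is regular. By \eqref{eq:voros} and an elementary integration, $\pm\int_\beta P\,dz$ is the value at $w=w(z_1)$ of
\begin{multline*}
t\big(w\sqrt\Theta-2E\log(w/2+\sqrt\Theta)\big)-2\int_w^\infty(P^W-t\sqrt\Theta)\,dw\\
+\sigma\log E+F(\sigma).
\end{multline*}
The first line is regular, since $w_0(z_1)$ stays away from $0$. So, with a sign independent of $\delta$,
\begin{equation}\label{eq:local}
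\Pi_\delta=(\text{regular})\pm\langle\delta,\gamma\rangle\big(\sigma\log E+F(\sigma)\big).
\end{equation}

\emph{Independence.} Let $L$ be the field generated by $\log E$ and the regular series. It is stable under the $D_a$. We claim that the series $F^{(i)}(\sigma)$, $i\geq0$, are algebraically independent over $L$.

Continuation around $E_0=0$ adds $2\pi i$ to $\log E$, and fixes the $F^{(i)}(\sigma)$ and the regular series. So it is enough to exclude a relation with regular coefficients. Expand these in $\C[[E_0,b]]((t^{-1}))$. Since $E=E_0+O(t^{-2})$, we may use $E$ in place of $E_0$ as a formal variable. A monomial $E^lb^\nu t^{-m}$ equals $\sigma^lb^\nu t^{-l-m}$. In each coefficient $l\geq0$ and $m$ is bounded below, so only finitely many monomials have given values of $\nu$ and $l+m$. Collecting terms with the same $\nu$ and $l+m$ therefore yields a nontrivial relation over $\C[\sigma]$. This contradicts Lemma \ref{lem:holder} and proves the claim.

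For any polynomial $\tilde h$, we may now define a derivation over $L$ by $F^{(i)}(\sigma)\mapsto\tilde h^{(i)}(\sigma)$. It commutes with the $D_a$ by the chain rule. By \eqref{eq:local}, a suitable $\tilde h$ gives the required values on the $\Pi_\delta$, and the derivation then preserves $\D$.
\end{proof}

\section{Vanishing cycles}

\begin{lem}\label{lem:cycles}
There is a set of vanishing cycles that spans $H$ and is connected under the relation $\langle\gamma,\delta\rangle\neq0$.
\end{lem}

\begin{proof}
If $g\geq3$, the complement of $Q^\circ$ is the cone over the dual variety of the bicanonical curve. This is an irreducible hypersurface, and its general point has a single multiple zero, which is double. Thus $\pi_1(Q^\circ)$ is generated by mutually conjugate meridians. Each acts on $H$ by the transvection in its vanishing cycle. The loop $e^{i\theta}q$ acts by $-1$, so no nonzero vector is orthogonal to all of these cycles, and they span $H$. The span of one connected component of them is invariant under all the transvections. It therefore contains all of the cycles, and equals $H$.

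If $g=2$, write $Y$ as $y^2=\prod_{i=1}^6(x-e_i)$ and take $q=(x-a)(x-b)\,dx^2/y^2$. Then $\Sigma_q$ is an unramified double cover of the curve $w^2=(x-a)(x-b)\prod(x-e_i)$. Move $a$ to the six points $e_i$ along arcs that avoid $b$ and meet only at $a$. The six vanishing cycles are the preimages of the circles over these arcs, so any two have intersection number $\pm2$. A skew $6\times6$ matrix with off-diagonal entries $\pm1$ has odd Pfaffian. Hence the six cycles form a basis of $H$.
\end{proof}

\begin{remark}
Much more is known about this monodromy; see \cite{bs}.
\end{remark}

Put $N_k=n\binom{n+k}{n}+\binom{n+k+1}{n}-1$.

\begin{thm}\label{thm:formal}
The series $D^\alpha\Pi_\gamma$, for $|\alpha|\leq k$ and $\gamma\in H$, have transcendence degree at least $N_k$ over $\C(x)$.
\end{thm}

\begin{proof}
The intersection form gives a Poisson bracket on $\Sym H$, the ring of polynomials on $H^*$. View $\Pi$ as a point of $H^*\otimes\D$. Let $\mathfrak L$ be the set of $G\in\Sym H$ for which $\D$ has a derivation $\partial_G$ over $\C[x]$, commuting with the $D_a$, such that
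$$\partial_G\Pi_\delta=\{\delta,G\}(\Pi)\quad\text{for all }\delta\in H.$$
Taking commutators shows that $\mathfrak L$ is a Lie subalgebra.

Let $C\subset H$ be the closed cone of vectors all of whose powers lie in $\mathfrak L$. It contains the vanishing cycles, by Lemma \ref{lem:derivation}. For $\gamma\in C$, the linear Hamiltonian flow of $\gamma^2$ preserves each $\mathfrak L\cap\Sym^mH$, and so it preserves $C$. Thus $\delta+\C\gamma\subset C$ whenever $\delta\in C$ and $\langle\delta,\gamma\rangle\neq0$. Since $C$ is closed, a subspace $H'\subset C$ that is not orthogonal to $\gamma$ satisfies $H'+\C\gamma\subset C$. Lemma \ref{lem:cycles} now gives $C=H$. Powers of vectors span $\Sym H$, so $\mathfrak L=\Sym H$.

Let $\mathbb F$ be the fraction field of $\D$. The transcendence degree in question is at least the rank over $\mathbb F$ of the matrix $(\partial_GD^\alpha\Pi_\delta)$. Consider the formal map
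$$f(\xi)=\sum_\alpha D^\alpha\Pi\;\xi^\alpha/\alpha!$$
from $\mathbb F^n$ to $H^*\otimes\mathbb F$. The entries of the matrix are the derivatives at $0$ of $\{\delta,G\}\circ f$. Hence its rank is that of the linear map taking a polynomial $G$ over $\mathbb F$ to the $k$-jet of $(dG)\circ f$.

The map $\dot q\mapsto\dot q\,dz/\sqrt q$ identifies $Q(Y)$ with the odd holomorphic $1$-forms on $\Sigma_q$. The leading terms in $t$ therefore show that $f$ is an immersion. In suitable formal coordinates, $f(\xi)=(\xi,0)$. The $k$-jet of $(dG)\circ f$ then consists of the $k$-jets of the $n$ normal derivatives of $G$, together with the $(k+1)$-jet of $G(\xi,0)$ modulo constants. These are arbitrary, so the rank is $N_k$.
\end{proof}

\section{Jets}\label{sec:jets}

In suitable Darboux coordinates on $\X^*$, a germ of a Lagrangian immersion has the form
\begin{equation}\label{eq:darboux}
f=(\xi,(\nabla G)\circ\xi),
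\end{equation}
where $\xi$ is a local biholomorphism to $\C^n$ and $G$ is a function. The source point and the $k$-jets of $\xi$ and $\nabla G$ are local coordinates on $J^k$. Thus $J^k$ is smooth of dimension $n+N_k$.

For $k\geq1$, it is defined among jets of immersions by the vanishing of the $(k-1)$-jet of the pulled-back symplectic form, so it is algebraic. The fiber of $J^1\to J^0$ is the connected manifold of Lagrangian frames, and each later map $J^{k+1}\to J^k$ is an affine bundle. Hence $J^k$ is irreducible, as is its fiber $J^k_\phi$ over any $\phi\in Q(Y)$.

\begin{thm}\label{thm:jets}
The image of $j^k\hol$ is Zariski dense in $J^k$.
\end{thm}

\begin{proof}
Fix $q_0\in Q^\circ$. By Lemma \ref{lem:loops} there are positive loops $c_1,\dots,c_{2n}$ whose odd parts $\gamma_i$ form a basis of $H$. Write $\lambda_i=\lambda_{c_i}$. For $q$ near $q_0$ and $|\alpha|\geq1$, Lemma \ref{lem:wkb}(1) and Cauchy's estimates show that $(\partial^\alpha\log\lambda_i)(t^2q)$ has the asymptotic expansion $D^\alpha\Pi_{\gamma_i}$ as $t\to+\infty$.

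By Theorem \ref{thm:formal}, we can select a family $y$ of $N_k-2n$ of the functions $\partial^\alpha\log\lambda_i$, with $1\leq|\alpha|\leq k$, whose expansions are algebraically independent over $\C(x)$. The $n+N_k$ functions $\phi_a$, $y$, $\lambda_i$ are algebraic over the field generated by the coordinates of $j^k\hol$. It suffices to show that they are algebraically independent.

Suppose that $\sum_\nu R_\nu(\phi,y)\lambda^\nu=0$, where the sum is finite and nonempty and the polynomials $R_\nu$ are nonzero. Each $R_\nu(\phi,y)$ has a nonzero asymptotic expansion. Choose $q$ near $q_0$ so that none of the leading coefficients vanishes, and so that the numbers
$$\re\sum_i\nu_i\oint_{c_i}\sqrt q\,dz$$
are distinct. This is possible because the real parts of the $2n$ periods are real local coordinates on $Q^\circ$: an odd holomorphic form with imaginary periods is zero. Along $\phi=t^2q$, one term of the sum is then exponentially larger than all the others, a contradiction.
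\end{proof}

It remains to show that an excess intersection imposes arbitrarily many conditions on jets. The argument is that of Tougeron's transversality theorem \cite{tougeron}.

\begin{lem}\label{lem:tougeron}
Let $\phi\in Q(Y)$, and let $Z\subset J^k$ be a closed algebraic set of codimension at least $n$. There are closed algebraic sets $T_l\subset J^{k+l}_\phi$, all defined over one finitely generated field, with codimension tending to infinity and with the following property. If $f$ is a germ of a Lagrangian immersion and $\phi$ is a nonisolated point of $(j^kf)^{-1}(Z)$, then $j^{k+l}f(\phi)\in T_l$ for every $l$.
\end{lem}

\begin{proof}
Let $I_f$ be the ideal of the local ring $(\mathcal O_\phi,\mathfrak m)$ generated by the pullbacks of the equations of $Z$ under $j^kf$. Define $T_l$ by
$$\dim\mathcal O_\phi/(I_f+\mathfrak m^{l+1})>l.$$
This is a closed rank condition on the $(k+l)$-jet of $f$. It is defined over any field of definition of $\X$, the symplectic form, $Z$ and $\phi$. If it fails, Nakayama's lemma gives $\mathfrak m^l\subset I_f$, so $I_f$ has colength at most $l$. Consequently $T_{l+1}$ lies in the preimage of $T_l$. Moreover, the jets of $f$ lie in every $T_l$ exactly when $\phi$ is a nonisolated point of $(j^kf)^{-1}(Z)$.

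The codimension of $T_l$ is nondecreasing. Suppose that it is constant for $l\geq l_0$. Then each component of $T_l$ of least codimension is the full preimage of a component of $T_{l_0}$. There are finitely many of these, so one of them has its preimage in $T_l$ for all $l\geq l_0$. Thus there is a jet, every extension $f$ of which has $\phi$ as a nonisolated point of $(j^kf)^{-1}(Z)$.

Write one extension in the form \eqref{eq:darboux}, with $\phi$ and $\xi(\phi)$ at the origin. Let $m=k+l_0+2$. Perturb $G$ and the components of $\xi$ by small linear combinations of the monomials of degrees $m,\dots,m+k+1$. This preserves the given jet. At any point other than the origin, these monomials span all $(k+1)$-jets of functions. So, away from the origin, evaluation of $j^kf$ is a submersion from the space of pairs (perturbation, point) to $J^k$.

The preimage of $Z$ under this submersion has codimension at least $n$. Hence for almost every perturbation, $(j^kf)^{-1}(Z)$ is discrete in a punctured neighborhood of $\phi$. Being analytic, it cannot have $\phi$ as a nonisolated point. This is a contradiction.
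\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Consider the countable ring of functions on $Q(Y)$ generated over $\Q$ by the coordinates $\phi_a$ and by the traces and their derivatives. Let $\E_Y$ be the union of the zero sets of its nonzero elements. Evaluation at a point $\phi\notin\E_Y$ is injective on this ring. By Theorem \ref{thm:jets}, for every $m$ the coordinates of $j^m\hol(\phi)$ then generate a field of transcendence degree at least $\dim J^m$ over $\Q$.

Let $A$ be a positive-dimensional component of $(j^k\hol)^{-1}(Z)$ that contains a point $\phi\notin\E_Y$. Since $J^k$ is smooth, $\codim A\leq\codim Z$. Suppose that the inequality is strict. Intersect $Z$ with the preimages of $\dim A-1$ general affine hyperplanes of $Q(Y)$ through $\phi$. The base locus $J^k_\phi$ has codimension $n$, so the resulting set $Z'$ has codimension at least $n$. The point $\phi$ is still nonisolated in $(j^k\hol)^{-1}(Z')$.

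Apply Lemma \ref{lem:tougeron} to $Z'$, and let $c$ be the transcendence degree of the common field of definition of the $T_l$. Since $j^{k+l}\hol(\phi)\in T_l$, we have
$$\dim J^{k+l}\leq c+\dim T_l$$
for every $l$. This is false when $l$ is large.
\end{proof}

\end{document}
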